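\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\A}{{\mathbf A}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\sL}{{\mathscr L}}
\newcommand{\sN}{{\mathscr N}}
\newcommand{\sC}{{\mathscr C}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\ft}{{\mathfrak t}}
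\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\As}{{\rm As}}
\newcommand{\Sel}{{\rm Sel}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\db}{\bar\partial}

\title[The main conjecture for Asai representations]{The Iwasawa main conjecture for Asai representations of Bianchi modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the cyclotomic Iwasawa main conjecture, up to a power of $p$, for the Asai representation of an ordinary Bianchi cusp form of weight at least $4$, at a split prime $p$ and under hypotheses on the residual representation. Both divisibilities come from Eisenstein congruences in the first coherent cohomology of ${\rm U}(2,2)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A $p$-adic $L$-function is expected to generate the characteristic ideal of a Selmer group (\cite{gr}). For the Asai representation of a cusp form on $\GL_2$, the $p$-adic $L$-function was constructed by Loeffler and Williams over imaginary quadratic fields (\cite{lw}) and by Namikawa over CM fields (\cite{na}). In this paper, we relate it to the Selmer group when the base field is imaginary quadratic.

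Over a real quadratic field, the Asai representation occurs in the cohomology of a Hilbert modular surface, and an Euler system bounds its Selmer group (see \cite{glz}). Over an imaginary quadratic field, it has a repeated Hodge--Tate weight and no such realization is known. Calegari, Geraghty and Harris (\cite{cgh}) reach the twist which occurs in an adjoint representation. Berger (\cite{be1}, \cite{be2}) showed that suitable congruences with cusp forms on ${\rm U}(2,2)$ would produce Selmer classes. But the Eisenstein series induced from a Bianchi form is not holomorphic, so the method of \cite{su14} does not supply the congruences. To our knowledge, neither divisibility in the main conjecture was known for a form that is not of CM type or a twist of a base change.

We now state the result. Let $K$ be an imaginary quadratic field, with quadratic character $\chi_K$ and conjugation $c$. Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_2(\A_K)$ with archimedean parameter $z\mapsto\diag((z/\bar z)^{\frac{k+1}2},(\bar z/z)^{\frac{k+1}2})$, so that its classical weight is $k+2$. Let $\omega$ be the restriction of its central character to $\A_\Q^\times$. Fix a prime $p=\fp\bar\fp$ split in $K$ and an isomorphism $\C\cong\C_p$. We assume that $\pi$ is unramified and ordinary at each $v\mid p$. This means that $\pi_v$ is induced from unramified characters $\alpha_v,\beta_v$ with $p^{(k+1)/2}\alpha_v(p)$ a $p$-adic unit.

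Let $\cO$ be the ring of integers of a large finite extension of $\Q_p$. Let $\rho:G_K\to\GL_2(\cO)$ be the representation with $L(s,\rho)=L(s-\frac{k+1}2,\pi)$, and $\As(\rho)$ its tensor induction to $G_\Q$. Fix an even power $\chi_0$ of the Teichm\"uller character and put
\[
 M=\As(\rho)(2k+2)\otimes\chi_0,\qquad T=M^\vee(1).
\]
Then $L(0,M)=L(k+1,\As(\pi)\otimes\chi_0)$ is a critical value. Let $F^+T$ be the line in the ordinary filtration of $T|_{G_{\Q_p}}$.

Let $\Gamma$ be the Galois group of the cyclotomic $\Z_p$-extension of $\Q$ and $\Lambda=\cO[[\Gamma]]$. Let $\bT$ be the twist of $T\otimes\Lambda$ by the inverse of the tautological character. Greenberg's Selmer group consists of the classes in $H^1(\Q,\bT\otimes_\Lambda\Lambda^\vee)$ which are unramified outside $p$ and vanish in $H^1(\Q_p,(\bT/F^+)\otimes_\Lambda\Lambda^\vee)$. We write $X$ for its Pontryagin dual.

The $p$-adic Asai $L$-function $\sL_p\in\Lambda[1/p]$ is characterized by
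\begin{equation}\label{eq:Lp}
 \sL_p(\chi)=\frac{L^{(p)}(k+1,\As(\pi)\otimes\chi)}{\Omega\cdot\gamma_p(\chi)},\qquad
 \gamma_p(\chi)=\prod_{\lambda\in\{\alpha_\fp\alpha_{\bar\fp},\,\alpha_\fp\beta_{\bar\fp},\,\beta_\fp\alpha_{\bar\fp}\}}\gamma(k+1,\lambda\chi_p).
\end{equation}
Here $\chi$ is $\chi_0$ times a finite-order character of $\Gamma$, at which $\sL_p$ is evaluated, and $\Omega\ne0$ is a period. This is the function with $\alpha=0$ in \cite{na}, with the full Euler factors at the bad primes. For the parity of $\chi$ we follow \cite{lw}. We write $\varepsilon$ for the cyclotomic character and use a bar for residual representations.

\begin{thm}\label{thm:main}
Let $k\ge2$, $p\ge7$ and $p>k+2$. Assume that
\begin{itemize}
\item[(Im)] the image of $\bar\rho\times\bar\rho^c$ contains a conjugate of $\SL_2(\F_p)\times\SL_2(\F_p)$;
\item[(Dist)] $\bar T|_{G_{\Q_p}}$ has no trivial constituent;
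\item[(Cent)] $\omega\chi_0^2\varepsilon^{2k+2}$ is residually non-trivial, and $\chi_K$ is not a power of $\omega$.
\end{itemize}
Then $X$ is a torsion $\Lambda$-module, and
\[
 {\rm char}_\Lambda(X)=(\sL_p)\quad\text{in }\Lambda[1/p].
\]
\end{thm}

\begin{cor}\label{cor:bk}
Under the same hypotheses, the Selmer group of the specialization of $\bT$ at a point $\kappa:\Lambda\to\overline\Q_p$ is finite if and only if $\kappa(\sL_p)\ne0$. In particular $H^1_f(\Q,T\otimes\varphi\otimes\Q_p)=0$ for every finite-order character $\varphi$ of $\Gamma$, as the Bloch--Kato conjecture predicts.
\end{cor}

\begin{rem}
\begin{enumerate}
\item If $\omega=\chi_0=1$ and $p>2k+3$, then (Dist) and (Cent) are automatic. Condition (Im) excludes CM forms and twists of base changes.
\item We do not determine the power of $p$, and we do not treat larger CM fields. The weights $2$ and $3$, and hence elliptic curves, are not covered. The proof uses an Eisenstein series at the point $s=k/2-1$, which must be non-negative.
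\item Following an idea of Wiles (\cite{wi}), we multiply one fixed Eisenstein class in coherent $H^1$ by a $p$-adic family of holomorphic Eisenstein series. We measure the integrality of the product by the polar parts of a formal primitive, in the manner of the Bruinier--Funke pairing (\cite{bf}). This takes the place of higher Hida theory (\cite{pi}). It shows that certain Fourier--Jacobi periods of the product are integral, whereas the same period of the Eisenstein series has $\sL_p$ in its denominator. Fourier--Jacobi coefficients of holomorphic Eisenstein series were used for congruences in \cite{zh} and \cite{hs}.
\item We obtain the congruences over group rings with tame level, as in \cite{dk}. The opposite divisibility then follows by comparing leading terms at Kolyvagin primes. This step is modelled on ideas of Kurihara (\cite{ku}) and Mazur--Rubin (\cite{mr}). It needs no Euler system of cohomology classes.
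\end{enumerate}
\end{rem}

After fixing notation in Section \ref{sec:not}, we add tame level to the Selmer groups and the $p$-adic $L$-functions in Section \ref{sec:set}. Section \ref{sec:eis} introduces the Eisenstein series. The integral structure on coherent cohomology is the subject of Section \ref{sec:coh}, and the periods are studied in Section \ref{sec:per}. Theorem \ref{thm:main} is proved in Section \ref{sec:main}. The local integrals are computed in Sections \ref{sec:tame}, \ref{sec:p} and \ref{sec:inf}.

\section{Notation}\label{sec:not}

\subsection{Basic notation}
We normalize class field theory geometrically. We write $\psi$ for the standard additive character, and $e(x)=e^{2\pi ix}$. Our $L$-functions have no archimedean factor, and a superscript indicates omitted primes.

Let $\Sigma$ be a finite set of primes different from $p$. It contains the primes at which $K$, $\pi$ or the auxiliary characters $\eta,\mu$ below are ramified. The letter $m$ denotes a product of distinct inert primes $\ell\notin\Sigma$ with $\ell\equiv1\bmod p$. Put $S=\Sigma\cup\{\ell\mid pm\}$. Let $\Delta_m$ be the maximal $p$-quotient of $(\Z/m)^\times$, and put
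\[
 R_m=\cO[[\Gamma\times\Delta_m]],\qquad \widehat R_m=\cO_{\C_p}[[\Gamma\times\Delta_m]],\qquad \cG=\Gamma/\Gamma^{p^n}\times\Delta_m .
\]
Let $\omega_n\in\Lambda$ generate the kernel of $R_m\to\cO[\cG]$.

From now on $\chi$ is $\chi_0$ times a character of $\cG$. We identify a family indexed by these $\chi$ with an object having coefficients in $\C_p[\cG]$, and we use the maximum norm on this ring. We fix a square root of $\chi_0$ and put $\tilde\chi=\chi^{1/2}\circ{\rm N}_{K/\Q}$, so that $\tilde\chi$ restricts to $\chi$. We use the same notation for characters of odd order.

Constants $C$ and the word \emph{bounded} are always uniform in $m$, $n$ and the integer $r$ below. We write $\doteq$ for equality up to a unit of $\cO_{\C_p}[\cG]$ and a non-zero constant which is uniform in this sense.

\subsection{The unitary group}
Let $G={\rm U}(2,2)$ be the group of the split skew-hermitian space with basis $e_1,e_2,e_1^*,e_2^*$. It acts on $\mathfrak D=\{Z\in{\rm M}_2(\C):Y=(Z-Z^*)/2i>0\}$. We put $\tau'=Z_{11}$ and $\tau=Z_{22}$, and $q^\xi=e({\rm tr}\,\xi Z)$ for a hermitian matrix $\xi$.

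Let $P$ and $Q$ be the stabilizers of $\langle e_1,e_2\rangle$ and $\langle e_1\rangle$, with unipotent radicals $N_P=\{{\bf n}(X)\}$ and $N_Q$. The Levi subgroup of $P$ is $\{{\bf m}(a):a\in\GL_{2/K}\}$, and $\bar{\bf n}(X)$ denotes the opposite unipotent elements. Put $B=P\cap Q$ and let $A$ be the diagonal torus. Let $U\cong K$ be the upper unipotent subgroup of the Levi of $P$. Let $H={\rm U}(1,1)\subset Q$ be the group of $\langle e_2,e_2^*\rangle$, with Borel subgroup $B_H=A_HN^+$ and opposite unipotent subgroup $N^-$. Let $\bw$ be the reflection exchanging $e_1$ and $e_1^*$ up to sign.

For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ put $j_1=cZ+d$ and $j_2=\bar c\,{}^tZ+\bar d$. For $w\in\{0,1\}$, a function or differential form on $\mathfrak D\times G(\A_f)$ has \emph{weight $w$} if it transforms under $G(\Q)$ by
\[
 V_w={\rm Sym}^k(j_1)\otimes{\rm Sym}^k(j_2)\otimes(\det j_1\det j_2)^w .
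\]
We view its values as polynomials in two row vectors. Evaluation at $((1,0),(1,0))$ is denoted by a superscript $\flat$. It is an eigenfunctional for $Q$.

We identify $G(\Q_p)$ with $\GL_4(\Q_p)$ using $\fp$ and the ordered basis $(e_1,e_2,e_2^*,e_1^*)$. The torus acts on the $\flat$-component by
\[
 \flat_w(t)=(t_4/t_1)^k(t_3t_4/t_1t_2)^w .
\]
For $g\in G(\A_f)$ with $g_p\in N_B(\Q_p)\,t\,G(\Z_p)$, put $\|g\|=|\flat_w(t)|_p$, the weight being understood. Scalar forms are the case $k=0$ of this notation.

Let $B'=AN'$ be the Borel subgroup for the order $(1,3,2,4)$, so that $N'=N^-N_Q$. Put $N_0'=N'(\Z_p)$. For $t=\diag(p^{n_1},\dots,p^{n_4})$ with $n_1\ge n_3\ge n_2\ge n_4$, we define an operator on $N_0'$-invariant vectors of weight $w$ by
\[
 U_t=\frac{t_3t_4^2}{t_1^2t_2\,\flat_w(t)}\sum_{x\in N_0'/tN_0't^{-1}}xt .
\]
Finally we put $t_0=\diag(p^3,p,p^2,1)$.

\section{Settings on Asai representations}\label{sec:set}

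In this section, we extend both sides of the main conjecture from $\Lambda$ to $R_m$.

Condition (Im) and $p\ge7$ imply that $\bar\rho$ is decomposed generic, has enormous image on $G_{K(\zeta_p)}$, and is scalar on some element outside $G_{K(\zeta_p)}$. By \cite[Theorems 1.3 and 4.1]{ya} and \cite[Theorem 5.5.1]{acc}, $\rho$ therefore satisfies local-global compatibility away from $p$. Moreover, for $v\mid p$ it has the unramified subcharacter $\alpha_v|\cdot|^{-(k+1)/2}$.

\subsection{Selmer groups}
Define $\bT$ over $R_m$ in the same way as over $\Lambda$. For $\ell\nmid pm$, let $P_\ell\in R_m$ be the element with $P_\ell(\chi)=L_\ell(k+1,\As(\pi)\otimes\chi)^{-1}$. These values are non-zero. Let $H_\ell$ be the torsion-free quotient of $H^1(I_\ell,T)$. For an $R_m$-module $N$, put
\[
 \Sel^\Sigma_m(N)=\ker\bigl(H^1(G_{\Q,S},\bT\otimes N)\to H^1(\Q_p,(\bT/F^+)\otimes N)\bigr).
\]
Let $\Sel_m(N)$ be the subgroup of classes which vanish in $H_\ell\otimes N$ for all $\ell\in\Sigma$. Since $\Lambda^\vee$ is divisible, $\Sel_1(\Lambda^\vee)$ is the dual of $X$.

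\begin{lem}\label{lem:sel}
The functors $\Sel_m$ and $\Sel_m^\Sigma$ are the kernels of square matrices over $R_m$. Up to units, their determinants satisfy $D_m^\Sigma=D_m\prod_{\ell\in\Sigma}P_\ell$, and the image of $D_m$ in $\Lambda$ is $D_1\prod_{\ell\mid m}P_\ell$.
\end{lem}
\begin{proof}
Take the fibre of $R\Gamma(G_{\Q,S},\bT)\to R\Gamma(\Q_p,\bT/F^+)$. Take also the fibre of the map from this complex to $\bigoplus_{\ell\in\Sigma}R\Gamma(\F_\ell,H_\ell\otimes R_m)[-1]$. Both are perfect complexes. By (Dist), their first cohomology groups with coefficients in $N$ are the two Selmer groups.

Their residual cohomology lies in degrees $1$ and $2$, by Poitou--Tate duality and the irreducibility of $\bar T$. Their Euler characteristic is zero, because $T^{c=-1}$ and $T/F^+$ both have rank $3$. So each is represented by a square matrix. Relaxing the condition at $\ell$ multiplies the determinant by $P_\ell$, since $H_\ell$ is dual to $M^{I_\ell}$.
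\end{proof}

In particular $X$ is torsion if and only if $D_1\ne0$, and then ${\rm char}_\Lambda(X)=(D_1)$.

\subsection{$p$-adic $L$-functions with tame level}
Let $\sigma$ be a finite-order character of the Galois group of the $\Z_p^2$-extension of $K$.

\begin{prop}\label{prop:measures}
There are bounded elements $\sL_m,\sN_m\in\widehat R_m[1/p]$, with $\sL_1=\sL_p$, such that
\[
 \sL_m(\chi)=\frac{L^{(pm)}(k+1,\As(\pi)\otimes\chi)}{\Omega\cdot\gamma_p(\chi)},\qquad
 \sN_m(\chi)=\prod_{\lambda\in\{\sigma,\sigma^{-c}\}}\frac{L^S(\frac{k+1}2,\pi\otimes\tilde\chi\lambda)}{\Omega\prod_{v\mid p}\gamma(\frac{k+1}2,\alpha_v\tilde\chi_v\lambda_v)} .
\]
\end{prop}
\begin{proof}
We use the known constructions at a single critical point and change only the tame test vectors. For $\ell\mid m$, let $W_\ell\in\pi_\ell$ be the vector whose Kirillov function is the characteristic function of $1+\ell\cO_{K,\ell}$. It is a $\Z[\ell^{-1},\zeta_\ell]$-linear combination of translates of the spherical vector. Translations away from $p$ preserve integral cohomology, so the use of $W_\ell$ introduces no denominator.

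Let $\Phi$ be a Schwartz function on $\A_f^2$. By \cite[Section 7]{na}, the product of the local integrals
\[
 \int_{N\backslash\GL_2(\Q_\ell)}W_\ell(g)\,\Phi_\ell((0,1)g)\,\chi(\det g)|\det g|^{k+1}dg
\]
is a constant times ${\rm vol}(\mathcal K)$ times a $\chi$-weighted sum of cup products. These are taken on the components of the modular curve whose level $\mathcal K$ fixes the data. They pair the class of the Bianchi form with the Eisenstein class of weight $2k+2$ attached to $\Phi$. The constant is archimedean, and it is non-zero by \cite[Theorem 7.5]{lw}. We choose the data as follows.
\begin{itemize}
\item At $p$ we take the data of \cite{na}, with the normalizations which make both classes integral. By \cite[Proposition 10.1]{na}, the integral is ${\rm vol}(\mathcal K_p)\gamma_p(\chi)^{-1}$ up to a group element.
\item At $\ell\in\Sigma$ we fix a finite sum of data which gives the local $L$-factor for all unramified twists (see \cite[Section 2.6]{lw}).
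\item At $\ell\mid m$ we take $W_\ell$ and the characteristic function of $(0,1)+\ell^2\Z_\ell^2$. Let $\mathcal K_\ell$ be defined by $(0,1)g\equiv(0,1)\bmod\ell^2$ and $\det g\equiv1\bmod\ell$. The integral is ${\rm vol}(\mathcal K_\ell)$.
\end{itemize}
After smoothing at a prime $\ell'\notin S$, Eisenstein classes of a fixed weight have denominators independent of the level (\cite{ki}). Descent from principal level to $\mathcal K_\ell$ costs nothing for $\ell\mid m$, because $\mathcal K_\ell$ is a pro-$\ell$ group. Smoothing multiplies the result by $\ell'^2(1-(\omega\chi^2\varepsilon^{2k+2})({\rm Frob}_{\ell'}))$. By (Cent) this is a unit for a suitable $\ell'$. This gives $\sL_m$.

Each factor of $\sN_m$ is the modular symbol measure of the ordinary form $\pi$ (\cite{wil}). We use $W_\ell$ at $\ell\mid m$ and a depleted vector at $\Sigma$, and we sum over ray classes modulo $mp^n$. The tame local integrals are then equal to $1$.
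\end{proof}

We put $\sL_m^\Sigma=\sL_m\prod_{\ell\in\Sigma}P_\ell$. The interpolation formula shows that $\sL_{m\ell}$ maps to $P_\ell\sL_m$.

\begin{lem}\label{lem:sigma}
For every point $\kappa:\Lambda\to\overline\Q_p$ there is a $\sigma$ with $\kappa(\sN_1)\ne0$.
\end{lem}
\begin{proof}
Each factor of $\kappa(\sN_1)$ is the value at $\sigma$ or $\sigma^{-c}$ of a translate of the two-variable $p$-adic $L$-function of $\pi\otimes\tilde\chi_0$. This function is non-zero, since the Euler product converges absolutely at $\frac{k+1}2\ge\frac32$. So $\kappa(\sN_1)$ is a non-zero Iwasawa function of $\sigma$. Such a function cannot vanish at all characters of finite order.
\end{proof}

\section{Eisenstein series}\label{sec:eis}

In this section, we define a fixed Eisenstein class $E_0$ of weight $0$ and a family $\cE$ of holomorphic Eisenstein series.

\subsection{Eisenstein classes}
Let $\pi'$ be a finite-order twist of $\pi$. Let $I(\pi',s)$ be the representation induced unitarily from $\pi'|\det|_K^s$ on $P$, and put $s_w=k/2+w-1$. Through the Eichler--Shimura--Harder map, a finite section $f\in I(\pi',s_w)_{\rm fin}$ gives a closed $V_w$-valued $1$-form on $\{Y>0\}\times G(\A_f)$. We pull it back to $\mathfrak D$, take its $(0,1)$-part, and form the Eisenstein series $E(f)$.

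By (Im), no twist of $\pi$ is conjugate self-dual, so the series has no pole in ${\rm Re}(s)\ge0$. Thus $E(f)$ is a $\db$-closed $(0,1)$-form of weight $w$. Its constant term along $Q$ is zero.

We write $I(\pi',s_w)_p={\rm Ind}_B(a_2,a_1,b_2,b_1)$. Here $a_1,a_2$ are the twists of $\alpha_\fp,\beta_\fp$, and $b_2^{-1},b_1^{-1}$ are those of $\alpha_{\bar\fp},\beta_{\bar\fp}$. The values of $(a_1,a_2,b_1,b_2)$ at $p$ have valuations
\begin{equation}\label{eq:slopes}
 (\tfrac12-k-w,\ \tfrac32-w,\ w-\tfrac32,\ k+w-\tfrac12).
\end{equation}
Let $f^{\rm big}\in{\rm Ind}_B(b_2,a_2,b_1,a_1)$ be supported on $B\bw N_0'$ and equal to $1$ on $\bw N_0'$. Let $f^{\rm ord}\in I(\pi',s_w)_p$ be its image under the standard intertwining operator.

Both vectors are eigenvectors of $\sum xt$ with eigenvalue $\delta_{B'}(t)^{-1/2}a_1(t_1)a_2(t_2)b_1(t_3)b_2(t_4)$. By \eqref{eq:slopes}, their $U_t$-eigenvalues are units. The intertwining integral shows that $f^{\rm ord}$ vanishes on the closed $B'$-orbit in $P\backslash PQ\cong{\bf P}^1$. As it is an eigenvector, its support in $PQ$ is $PN_0'$. Finally, $f^{\rm ord}(1)\in\pi'_p$ is the characteristic function of the integral points of the big cell of the Levi.

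\subsection{Choice of sections}
Fix an odd prime $\ell_0\ne p$ which is unramified for $K$ and $\pi$. Let $\eta$ be a Dirichlet character of $\ell_0$-power conductor and large $\ell_0$-power order. Put
\[
 \sC_m(\chi)=\frac{L^S(2,\chi\eta)\,L^S(1,\chi\eta\chi_K)}{\gamma(2,\chi_p\eta_p)\,\gamma(1,\chi_p\eta_p)} .
\]
By the functional equation, $\sC_1$ is the product of two Kubota--Leopoldt functions and some Euler factors at $\Sigma$, up to a constant and a unit. Washington's theorem (\cite{wa}) says that, for a fixed odd character $\varphi$, the value $L(0,\varphi\eta^{-1})$ is a $p$-adic unit for almost all $\eta$. The Euler factors are units when $\eta$ has large order. So we may assume that $\sC_1$ is a constant times a unit. Put $\pi_0=\pi\otimes\tilde\eta^{-1}$. We may also assume that $a_i/b_j\ne1,|\cdot|^{\pm1}$ for $I(\pi_0,s_0)_p$, which is then irreducible.

\begin{dfn}\label{dfn:sec}
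We define $f^0\in I(\pi_0,s_0)_{\rm fin}$ and $f^1_\chi\in I(\tilde\chi\tilde\eta\circ\det,0)$ as follows. Both are spherical outside $S$.
\begin{itemize}
\item For $\ell\in S\setminus\{p\}$, the section $f^1_{\chi,\ell}$ is supported on $P\bar N_P\bw$ and $f^1_{\chi,\ell}(\bar{\bf n}(X)\bw)=\Phi_\ell(X)$.
\item If $\ell\mid m$, then $\Phi_\ell$ is the characteristic function of a small lattice, and $f^0_\ell$ is spherical.
\item If $\ell\in\Sigma$, then $\Phi_\ell(0)=1$ and $\widehat\Phi_\ell$ is supported on invertible matrices. The section $f^0_\ell$ is supported on $P\bar{\bf n}(L)\bw$ for a small lattice $L$. On $\bar{\bf n}(L)\bw$ it equals a vector whose Whittaker function is non-zero at $1$.
\item At $p$ we take $f^0_p=f^{\rm ord}$. The section $f^1_{\chi,p}$ is the image, under the intertwining operator, of the characteristic function of ${\rm M}_2(\Z_p)$ on the big cell. Thus $f^1_{\chi,p}(1)=1$.
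\item At $\infty$, $f^1_\chi$ is the holomorphic vector of weight $\det j_1\det j_2$.
\end{itemize}
We put $E_0=E(f^0)$ and $\cE=(\sC_m(\chi)E(f^1_\chi))_\chi$. Let $f_\chi\in I(\pi\otimes\tilde\chi,k/2)_{\rm fin}$ be equal to $f^0f^1_\chi$ away from $p$ and to $f^{\rm ord}$ at $p$.
\end{dfn}

Note that $E_0$ does not depend on $m$ or $n$.

\subsection{Properties of the holomorphic family}

\begin{prop}\label{prop:hol}
The form $\cE$ is holomorphic. Its Fourier coefficients at $g\in B(\Q_p)\times G(\A_f^p)$ have norm at most $C\|g\|$. Its constant term is $\sC_m(\chi)f^1_\chi$ plus a section of $I((\tilde\chi\tilde\eta)^{-1}\circ\det,0)$. The elements $\sC_m$ are bounded.
\end{prop}
\begin{proof}
Eisenstein series are regular on the unitary axis, so $\cE$ inherits holomorphy from $f^1_\infty$. The middle Bruhat cell contributes to the constant term with an exponent that a holomorphic form cannot have. This gives the shape of the constant term.

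Let $g_0\in G(\A_f^p)$ move the sections at $S\setminus\{p\}$ into the big cell. Because of the places in $\Sigma$, only $\xi>0$ occur in the expansion at $g_0$. The $\xi$-th coefficient of $E(f^1_\chi)$ is the product of the following factors.
\begin{itemize}
\item At $\infty$ it is a constant, by homogeneity.
\item At $\ell\notin S$ it is a polynomial in $\chi\eta(\ell)\ell^{-2}$ with integer coefficients, divided by $L_\ell(2,\chi\eta)L_\ell(1,\chi\eta\chi_K)$ (\cite[Theorem 13.6]{sh}).
\item At $\ell\in S\setminus\{p\}$ it is $\widehat\Phi_\ell(\pm\xi)$.
\item At $p$, the section on the big cell is the convolution of $1_{{\rm M}_2(\Z_p)}$ with $(\chi\eta)_p^{-1}(\det)|\det|^{-2}$. By the Godement--Jacquet functional equation, the factor is
\[
 \pm\gamma(2,\chi_p\eta_p)\gamma(1,\chi_p\eta_p)\,(\chi\eta)_p(\det\xi)\,1_{{\rm M}_2(\Z_p)}(\xi).
\]
\end{itemize}
So $\cE$ is bounded at $g_0$. The same computation applies at ${\bf m}(a)g_0$ for all $a\in\GL_2(\A^p_{K,f}\times\cO_{K,p})$. These cusps meet every component of the Igusa tower. By the $q$-expansion principle (\cite[Chapter 8]{hi04}), $\cE$ is bounded at every $g\in G(\A_f^p)$. The general bound follows from the density of $B(\Q)$ in $B(\Q_p)$.

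The second part of the constant term is supported on the big cell at $p$, so it vanishes when $g_p=1$. Hence $\sC_m$ is itself one of the bounded coefficients.
\end{proof}

Let $r$ be large in terms of $\cG$, and put $\cE_r=p^{-2r}t_0^{-r}\cE$. This form is $N_0'$-invariant and is an eigenvector for $A(\Z_p)$. It satisfies the bound of Proposition \ref{prop:hol} with the same $C$. The value at $1$ of its section at $p$ is a unit.

\section{Cohomology classes}\label{sec:coh}

In this section, we define an integral structure on $(0,1)$-forms. We show that the Hecke translates of $E_0\cE_r$ are bounded for it.

We call a smooth function or form \emph{admissible} if it has uniform moderate growth and, on Siegel sets, decreases rapidly in $Y_{11}/Y_{22}$ together with all its derivatives. The forms $E(f)$ are admissible because their constant terms along $Q$ vanish. So are their products with holomorphic modular forms.

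A $\db$-closed $(0,1)$-form has an expansion $z=\sum_\xi z_\xi^{0,1}q^\xi$, where each $z_\xi$ is a closed $1$-form on the cone $\{Y>0\}$. A \emph{ray in the direction $v$} is a path $Y+yvv^*$ with $y\to\infty$. An admissible form decreases rapidly along rays in the directions $v\in{\bf P}^1(K)$.

\subsection{Formal primitives}

\begin{dfn}
Let $z$ be admissible and $\db$-closed. A \emph{formal primitive} of $z$ is a formal series $\fs$ in $e({\rm Re}\,\tau')$ whose terms are smooth functions on $\mathfrak D\times G(\A_f)$. It must transform like $z^\flat$ under $Q(\Q)$, and have the same level and character as $z$. We require that $\fs(\cdot,g)=\fs^\circ_g+\fs^+_g$ for each $g$, where
\begin{itemize}
\item $\fs_g^\circ$ is a smooth periodic function of moderate growth, with $\db\fs_g^\circ=z^\flat(\cdot,g)$, which tends to $0$ as ${\rm Im}\,\tau\to\infty$;
\item $\fs_g^+=\sum c(\xi,g)q^\xi$ is a formal power series in a root of $e(\tau')$, whose coefficients are holomorphic and are meromorphic at $e(\tau)=0$.
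\end{itemize}
The $c(\xi,g)$ with $\xi_{22}\le0$ are the \emph{polar coefficients} of $\fs$.
\end{dfn}

A polar coefficient is the limit, in the direction $e_2$, of the coefficient of $q^\xi$ in $\fs$. Hence it depends only on $\fs$, and it is equivariant under $A(\Q)N_P(\A_f)$.

If $F=\sum F(\xi,g)q^\xi$ is a holomorphic scalar modular form, then $\fs F$ is a formal primitive of $zF$. Its polar coefficients are the finite sums
\begin{equation}\label{eq:prod}
 \sum_{\xi'\ge0}F(\xi',g)\,c(\xi-\xi',g).
\end{equation}
Only polar coefficients of $\fs$ occur here, since $\xi'_{22}\ge0$.

\subsection{Bounding denominators}

\begin{prop}\label{prop:bdd}
Let $z$ be admissible, $\db$-closed and fixed by $G(\Z_p)$. Then $z$ has a formal primitive whose polar coefficients satisfy $|c(\xi,g)|\le C_z\|g\|$ for all $g$.
\end{prop}
\begin{proof}
Take a neat principal congruence subgroup $\mathcal K$ of level prime to $p$ which fixes $z$. The set $B(\Q)\backslash G(\A_f)/\mathcal K$ has finitely many representatives, which we choose in $G(\A_f^p)$. We expand at one of them, $g$. The stabilizer of this cusp is the semidirect product of a lattice in $N_P(\Q)$ and a torsion-free group $\Gamma_g\subset\SL_2(K)$.

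\emph{Step 1: a primitive at the cusp.} We choose the primitive $\fs_\xi$ of $z_\xi$ as follows.
\begin{itemize}
\item If $\xi$ has a negative eigenvalue, it tends to $0$ in the directions $v$ with $v^*\xi v<0$.
\item If $\xi\ge0$ has rank one, it tends to $0$ in the direction $\ker\xi$.
\item If $\xi>0$, it vanishes at $Y=\xi^{-1}$.
\item If $\xi=0$, it tends to $0$ in the direction $e_2$.
\end{itemize}
The Fourier coefficients of $z$ decrease rapidly in $\xi$, and the non-zero eigenvalues of $\xi$ are $\gg|\xi|^{-1}$ in size. So $\fs^\circ=\sum\fs_\xi q^\xi$ is a smooth function of moderate growth with $\db\fs^\circ=z$. All choices but the last are $\Gamma_g$-equivariant, so $\gamma\fs^\circ-\fs^\circ$ is constant for $\gamma\in\Gamma_g$.

By admissibility, $\fs^\circ$ has a limit $\langle v\rangle$ in each direction $v\in{\bf P}^1(K)$. It is the modular symbol of $z_0$ from $e_2$ to $v$. These symbols are $p$-adically bounded, because the divisors of degree zero on ${\bf P}^1(K)$ form a finitely generated $\Z[\Gamma_g]$-module.

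\emph{Step 2: global primitives.} We use the $p$-integral minimal compactification of level $\mathcal K$ (\cite[Chapter 7]{la}). The normalization of its boundary is a union of modular curves with good reduction. A high power of the discriminant form on these curves descends to the boundary, since it vanishes to high order at the cusps. By ampleness, a further power lifts to an integral scalar modular form $F_1$. The first Fourier--Jacobi coefficient of $F_1$ has no zero and has a unit as leading coefficient. Hence the formal Fourier--Jacobi series $F_1^{-1}$ has holomorphic coefficients with integral Fourier expansions.

Choose $F_2,\dots,F_a$ of the same large weight so that, over $\C$, the common zeros of all the $F_i$ are exactly the zero-dimensional cusps. Each $F_iz$ decreases rapidly at the whole boundary. Since the weight is large, the $L^2$ vanishing theorem on a complete K\"ahler manifold (\cite{de}) gives a smooth square-integrable automorphic section $b_i$ with $\db b_i=F_iz$. By elliptic estimates, the invariant norm of $b_i$ grows at most polynomially, with an exponent independent of the weight. Therefore $b_i$ itself tends to $0$ in every direction $v\in{\bf P}^1(K)$.

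The function $x_i=b_i-F_i\fs^\circ$ is holomorphic, periodic and of moderate growth. So its Fourier expansion is supported on $\xi\ge0$. Put
\[
 \fs=(\fs^\circ+x_1F_1^{-1})^\flat .
\]
The terms of $\fs$ of negative index are the unique primitives of moderate growth of the corresponding terms of $z^\flat$. The other terms are then determined by $F_1\fs=b_1^\flat$. This description is invariant under $Q(\Q)$, so $\fs$ is a formal primitive.

Let $u\in U(\Q)$ and $v=u^{-1}e_2$. The polar coefficients at $ug$ are the coefficients of $(x_1F_1^{-1}+\langle v\rangle)^\flat$ with $v^*\xi v\le0$. By equivariance under $A(\Q)N_P(\Q)$, it suffices to bound these.

\emph{Step 3: algebraization.} Let $\mathcal M$ be the space of $\Gamma_g$-invariant $V_w$-valued formal series supported on $\xi>0$. Let $\mathcal M_b$ be the subspace spanned by the $p$-integral series. We claim that
\begin{equation}\label{eq:koszul}
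 \text{the Koszul complex of $(F_1,\dots,F_a)$ on $\mathcal M/\mathcal M_b$ is acyclic.}
\end{equation}
Consider the coherent sheaf of cusp forms on the integral minimal compactification. By the theorem on formal functions, $\mathcal M_b$ is its completion along the cusp, tensored with $\C$. Likewise $\mathcal M$ is the completion of its complex fibre. The Koszul cohomology sheaves are coherent, and after inverting $p$ they are supported at the cusps. So both completions have the same Koszul cohomology, which proves \eqref{eq:koszul}.

For $0\ne\xi\ge0$, choose $v_\xi\in{\bf P}^1(K)$ equivariantly under $\Gamma_g$, with $v_\xi=\ker\xi$ in rank one. This is possible because $\Gamma_g$ acts freely on the $\xi>0$. The series $u_i=\sum F_i(\xi)\langle v_\xi\rangle q^\xi$ has bounded denominators. The sum $x_i+u_i$ is $\Gamma_g$-invariant. Taking limits along rays shows that its degenerate coefficients vanish, so $x_i+u_i\in\mathcal M$.

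Now $F_jx_i-F_ix_j=F_jb_i-F_ib_j$ is a holomorphic modular form, and hence has bounded denominators. Thus $(x_i+u_i)_i$ is a Koszul cocycle in $\mathcal M/\mathcal M_b$. By \eqref{eq:koszul}, there is $y\in\mathcal M$ such that $x_1-F_1y$ has bounded denominators. Then so has $x_1F_1^{-1}-y$. Since $y$ has no term with $v^*\xi v\le0$, the proposition follows.
\end{proof}

\subsection{Hecke operators at $p$}
We call $g\in Q(\Q_p)\times G(\A_f^p)$ \emph{standard} if $g_p\in B(\Q_p)N_0'$. Equivalently, the entries of $g_p$ satisfy $|g_{32}|\le|g_{33}|$. We say that an $N_0'$-invariant formal primitive has \emph{type $(C,\epsilon)$}, where $\epsilon\le C$, if its polar coefficients are at most $C\|g\|$ for standard $g$ and at most $\epsilon\|g\|$ for non-standard $g$.

\begin{lem}\label{lem:U}
If $\fs$ has weight $w$ and type $(C,\epsilon)$, then $U_t\fs$ has type $(C,|t_3/t_2|^{2-2w}\epsilon)$.
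\end{lem}
\begin{proof}
Put $d=n_3-n_2$ and $N^t=tN_Q(\Z_p)t^{-1}$. We take the representatives $x=n^-u$, with $n^-\in N^-(\Z_p/p^d)$ and $u\in N_Q(\Z_p)/N^t$. Fix $n^-$, and write $g_pn^-=bh$ with $b\in B(\Q_p)$ and $h\in H(\Z_p)$. Let $(\gamma,\delta)$ be the bottom row of $h$, and put
\[
 j=\max(d-{\rm ord}\,\gamma,\,-{\rm ord}\,\delta)\ge0 .
\]
The Iwasawa decomposition of $ht$ gives $\|gn^-ut\|=\|g\|\,|\flat_w(t)|\,|p|^{-2wj}$.

The subgroup $L=h^{-1}(N_P\cap N_Q)(\Z_p)h$ is normal in $N_Q(\Z_p)$. The function $u\mapsto c(\xi,gn^-ut)$ transforms by a character under left translation by $L$. So its sum over an $L$-orbit is either zero or $[L:L\cap N^t]$ times one of its values.

The group $L$ consists of the centre, the first rows proportional to $(\gamma,\delta)$, and the last columns proportional to ${}^t(\delta,-\gamma)$. Therefore the index is $p$ to the power
\[
 (n_1-n_4)+(n_1-n_3+j)+(n_2-n_4+j),
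\]
that is, $p^{2j}t_1^2t_2/t_3t_4^2$. After the normalization in $U_t$, each orbit thus contributes at most $|p|^{(2-2w)j}C\|g\|$.

If $g$ is non-standard, then $j=d$ and all the points $gn^-ut$ are non-standard. This gives the second bound.
\end{proof}

We say that $z$ has \emph{size at most $C$} if it has a formal primitive of type $(C,\epsilon)$ for every small $\epsilon>0$. Let $\mathbb H$ be the $\cO[\cG]$-algebra generated by the $U_t$ and by the spherical Hecke operators at the split primes outside $S$.

\begin{cor}\label{cor:size}
The forms $\ft(E_0\cE_r)$, for $\ft\in\mathbb H$, have bounded size.
\end{cor}
\begin{proof}
Since $I(\pi_0,s_0)_p$ is irreducible, $E_0$ is a linear combination of translates of a form fixed by $G(\Z_p)$. Proposition \ref{prop:bdd} and an average over $B'(\Z_p)$ give it a primitive of some type $(C,C)$. The form $E_0$ has weight $0$ and is a $U_{t_0}$-eigenform with unit eigenvalue. Repeated use of Lemma \ref{lem:U} therefore shows that it has size at most $C$.

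By \eqref{eq:prod} and Proposition \ref{prop:hol}, the product $E_0\cE_r$ has bounded size. At non-standard points we use only that each $\cE_r$ has bounded denominators, which are absorbed by letting $\epsilon\to0$. The operators $U_t$ do not increase the size, by Lemma \ref{lem:U} with $w=1$. Translations away from $p$ do not change it.
\end{proof}

\section{Integral expression of Fourier--Jacobi periods}\label{sec:per}

In this section, we define a period of $(0,1)$-forms of weight $1$. We bound it in terms of the size, and we evaluate it on $E(f_\chi)$. Let $\cH$ be the space of admissible $\db$-closed forms of weight $1$, modulo $\db$ of admissible functions.

\subsection{The period}
Fix a Hecke character $\mu$ of $K$ which extends $\chi_K$, is unramified at $p$, and has $\mu_\infty(z)=z/|z|$. Let $\omega_\psi$ be the Weil representation of $HN_Q$ on $\mathcal S(U(\A))$ which is dual to the one realized on holomorphic theta functions of index one.

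Let $\phi\in\mathcal S(U(\A_f))$, and complete it by the Gaussian at $\infty$. For a function $b$ of weight $1$, let $\Theta(b)$ be the integral of $b^\flat$ against the theta series of $\phi$ over $N_Q(\Q)\backslash N_Q(\A)$. It is a smooth modular form of weight one on $H$. If $b^\flat=\sum b_\xi(Y,g)q^\xi$, then unfolding the theta series gives, up to a constant,
\begin{equation}\label{eq:theta}
 \Theta(b)(\tau,g)=\sum_{\nu\in\Q}e(\nu\tau)\int_{U(\A_f)}(\omega_\psi(g)\phi)(u)\int_\C b_{\diag(1,\nu)}(Y_{y,v},ug)\,e^{-4\pi|v|^2}dv\,du .
\end{equation}
Here $y={\rm Im}\,\tau$ and $Y_{y,v}=\left(\begin{smallmatrix}1+|v|^2&\sqrt y\,v\\ \sqrt y\,\bar v&y\end{smallmatrix}\right)$.

The form $\db\Theta(b)$ depends only on $\db b$. Indeed, the lowering operator of $H$ acts on the Gaussian as a product of two lowering operators of $N_Q$, and one of these can be moved to $b$. In this way we define $\Theta(z)$ for $(0,1)$-forms so that $\Theta(\db b)=\db\Theta(b)$. It is a sum of two ordinary Fourier--Jacobi coefficients of components of $z$.

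Let $h=\sum_{\nu\ge0}h_\nu(g)e(\nu\tau)$ be a holomorphic Eisenstein series of weight one on $H$, induced from $\mu\sigma$. We take it spherical outside $\Sigma\cup\{p\}$, with Whittaker function $W_h=\prod W_{h,v}$ non-zero at $1$. Define
\[
 \cP(z;\phi)=\int_{H(\Q)\backslash H(\A)}\Theta(z)\,h\,dg .
\]
The measure gives volume $1$ to $H(\Z_\ell)$ for $\ell\nmid m$. For $\ell\mid m$ it gives volume $1$ to the principal congruence subgroup of level $\ell$.

\begin{lem}\label{lem:res}
The period converges and factors through $\cH$. There are finitely many $g_i\in H(\A_f^p)$ and constants $C_i$, depending only on $K$, such that for every formal primitive of $z$
\[
 \cP(z;\phi)=\sum_iC_i\int_{g_iH(\widehat\Z)}\sum_{\nu\ge0}h_\nu(g)\int_{U(\A_f)}c(\diag(1,-\nu),ug)\,(\omega_\psi(g)\phi)(u)\,du\,dg .
\]
\end{lem}
\begin{proof}
Let $b$ be an admissible function or form. Then $\Theta(b)$ involves only the difference between $b$ and its constant term along $P$. It is evaluated at points where $\det Y=y$ and the lattice minimum of $Y$ is bounded below. If this minimum exceeds $y^{1/4}$, the difference decreases rapidly in $y$ by uniform moderate growth. Otherwise it does so by admissibility. So $\Theta(b)$ decreases rapidly, and Stokes' theorem gives the first assertion.

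Next, $\Theta(z)=\db\Theta(\fs)$. By \eqref{eq:theta} and dominated convergence, the coefficient of $e(-\nu\tau)$ in $\Theta(\fs)$ tends to a constant times the inner integral of the statement as $y\to\infty$. Only finitely many of these limits are non-zero. Since $\db\Theta(\fs)$ decreases rapidly, $\Theta(\fs)$ differs from this polar part by $o(1)$. By Stokes' theorem, the period is a constant times the sum of the resulting residues of $\Theta(\fs)h\,d\tau$ at the cusps. This is the stated formula, where the $g_i$ represent $B_H(\Q)\backslash H(\A_f)/H(\widehat\Z)$.
\end{proof}

We now choose $\phi_\chi=\prod\phi_\ell$. The function $\phi_\ell$ is the characteristic function of $\cO_{K,\ell}$ for $\ell\notin S$, of $1+\ell\cO_{K,\ell}$ for $\ell\mid m$, and of a fixed small open subgroup of $\cO_{K,\ell}^\times$ for $\ell\in\Sigma$. At $p$, it equals $\tilde\chi_p^{-1}$ on a fixed open subgroup $A_0\subset\cO_{K,p}^\times=A_H(\Z_p)$ which fixes $h$, and it vanishes elsewhere. Put
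\[
 \cP_r(z)=p^{5r}\flat_1(t_0)^{-r}\bigl(\cP(t_0^rz_\chi;\phi_\chi)\bigr)_\chi\in\C_p[\cG].
\]
We take $r$ so large that $t_0^rN_0't_0^{-r}$ fixes $h$ and all the $\phi_\chi$.

\begin{prop}\label{prop:int}
The elements $\cP_r(\ft(E_0\cE_r))$, for $\ft\in\mathbb H$, are bounded.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:res} to $t_0^r\fs$, where $\fs$ has type $(C,\epsilon)$ as in Corollary \ref{cor:size}. The level of $\fs$ does not depend on $\epsilon$. So the contribution of the non-standard points $ugt_0^r$ tends to $0$ with $\epsilon$.

The point $ugt_0^r$ is standard exactly when $g_p\in N^+(\Z_p)A_H(\Z_p)N^-(p^r\Z_p)$. On this set the polar coefficients are at most $C|\flat_1(t_0)|^r$, and $h_\nu(g)$ and $\omega_\psi(g)\phi_\chi$ are bounded. It remains to examine the volumes.

At $p$, the integrand in $g$ is invariant under $N^+(\Z_p)$ and $N^-(p^r\Z_p)$. It is invariant under $A_0$, because $\fs$ and $\phi_\chi$ transform by inverse characters. This gives a bounded multiple of $p^{-r}$. The integrand in $u$ is invariant under $t_0^rU(\Z_p)t_0^{-r}$, which has volume $p^{-4r}$. At $\Sigma$ the levels are fixed. At $\ell\mid m$ the integrand is invariant under a pro-$\ell$ group, whose volume is a $p$-adic unit. So the factor $p^{5r}\flat_1(t_0)^{-r}$ makes the sum bounded.
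\end{proof}

\subsection{Unfolding}

\begin{prop}\label{prop:unfold}
We have $\cP_r((E(f_\chi))_\chi)\doteq\sN_m/\sL_m^\Sigma$ in $\C_p[\cG]$.
\end{prop}
\begin{proof}
The period is a Rankin--Selberg integral of Fourier--Jacobi type (\cite[Chapter 3]{grs}). We deform $f_\chi$ in $I(\pi\otimes\tilde\chi,s)$ and take ${\rm Re}(s)$ large. Only the orbit $P\bw Q$ contributes, because the centre of $N_Q$ acts trivially on the other one. The stabilizer of $P\bw$ in $HN_Q$ is $B_HL_0$, where $L_0$ consists of the ${\bf n}(X)$ with $X$ off-diagonal.

Conjugation by $\bw$ carries $L_0$ to the lower unipotent subgroup of the Levi of $P$. Integration over $L_0$ therefore replaces a section $f$ by its Whittaker function $W_f$ for this subgroup. The zero term of the theta series drops out by cuspidality, and the other terms form one orbit of $A_H(\Q)$. We obtain a Poincar\'e series over $N^+(\Q)\backslash H(\Q)$. Its generating function decreases rapidly as $y\to\infty$ and is $O(y^{{\rm Re}(s)-C})$ as $y\to0$. So we may unfold it against $h$, although $h$ is not cuspidal. The result is the product of the integrals
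\begin{equation}\label{eq:J}
 J_v(f)=\int_{N^+\backslash H}W_{h,v}(g)\int_{L_0\backslash N_Q}W_f(\bw ug)\,(\omega_\psi(ug)\phi_v)(1)\,du\,dg ,
\end{equation}
with a sum of two such terms at $\infty$. Both sides continue to $s=k/2$. The formula now follows from Propositions \ref{prop:ur}, \ref{prop:tame}, \ref{prop:p} and \ref{prop:inf}.
\end{proof}

\section{The main conjecture}\label{sec:main}

In this section, we prove Theorem \ref{thm:main}. Put $r_1=\rho\otimes\tilde\chi(k)$ and $r_2=r_1^{c\vee}(-1)$, viewed as representations of $G_K$ over $\cO[\cG]$. Then
\[
 \bT|_{G_K}={\rm Hom}(r_1,r_2),\qquad F^+\bT={\rm Hom}(r_1^-,r_2^+),
\]
where $r_i^+$ and $r_i^-$ are the ordinary sub and quotient at $\fp$.

Let $\lambda:\mathbb H\to\cO[\cG]$ be the system of eigenvalues of $(E(f_\chi))_\chi$. We twist all Satake parameters by $|\cdot|^{-1/2}$, so that $\lambda$ corresponds to $r_1\oplus r_2$. Let $\fm$ be the maximal ideal defined by $\lambda$. A subscript $\fm$ denotes the sum of the generalized eigenspaces whose eigenvalues are integral and congruent to $\lambda$. For each $\chi$, we work at a level which fixes $E_0\cE_r$.

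\subsection{The Eisenstein component}

\begin{prop}\label{prop:spec}
Suppose that $\ft\in\mathbb H$ kills every system of eigenvalues at $\fm$ occurring in the cuspidal coherent cohomology of weight $1$. Then $\lambda(\ft)\sC_m\sN_m/\sL_m^\Sigma$ is bounded in $\C_p[\cG]$.
\end{prop}
\begin{proof}
\emph{Step 1: systems which are not at $\fm$.} By (Im), the commutator subgroup of $G_K$ has elements with images $(-1,-1)$ and $(1,\diag(2,\frac12))$ under $(\bar r_1,\bar r_2)$. By the Chebotarev theorem, the first excludes parameters which contain an algebraic Hecke character. The second excludes parameters $\pi'\boxplus\pi'|\cdot|^a$ with $a\in\Z$, whose Hecke polynomials are squares modulo $p$ at primes congruent to $1$.

\emph{Step 2: the boundary map.} Let $H^1$ be the Dolbeault cohomology of forms of weight $1$ and uniform moderate growth. By \cite{su}, it is the coherent cohomology of the canonical extension, and it is computed by automorphic forms.

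Suppose that an admissible form equals $\db b$ with $b$ of uniform moderate growth. Then $b$ converges to a holomorphic modular form on the boundary curves, and $b$ is admissible if this form is zero. So the kernel of $\cH\to H^1$ is finite-dimensional, and its parameters contain an algebraic Hecke character. Thus $\cH_\fm\to H^1_\fm$ is injective.

Decompose $H^1_\fm$ by cuspidal support (\cite{fr}). By Step 1, a non-cuspidal summand has support $(P,\pi'|\cdot|^s)$, where ${\rm Re}(s)\ge0$ and no twist of $\pi'$ by a power of $|\cdot|$ is conjugate self-dual. The corresponding Eisenstein series are regular. The constant term therefore identifies the automorphic forms of this support with the representation induced from $\pi'|\cdot|^s\otimes\C[\log|\det|]$.

By Shapiro's lemma, the $H^1$ of this representation vanishes unless $s=k/2$. In that case it is induced from the $\pi'$-part of the cuspidal $H^1$ of the Bianchi manifolds. Let $\partial(z)$ denote the de Rham class of $z_0$. We conclude that the kernel of $\partial$ on $H^1_\fm$ is the cuspidal part.

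\emph{Step 3: the product.} Let $z=E_0\cE_r$. The terms $(E_0)_{-\xi}\cE_r(\xi)$ of $z_0$ with $\xi\ne0$ have the equivariant primitives of Step 1 of Proposition \ref{prop:bdd}. So $\partial(z)$ is the product of the two constant terms. It has four parts, which belong to
\[
 \pi\tilde\chi,\qquad\pi\tilde\chi^{-1}\tilde\eta^{-2},\qquad\pi^{c\vee}\tilde\chi\tilde\eta^2,\qquad\pi^{c\vee}\tilde\chi^{-1}.
\]
By (Im), $\bar\rho$ has no self-twist and is not a twist of $\bar\rho^{c\vee}$. So the second and third parts are not at $\fm$, because $\bar\eta$ is ramified at $\ell_0$. The fourth is not at $\fm$, because $\bar\varepsilon^k\ne1$.

The section of the first part agrees with $u\sC_mf_\chi$ on $PQ(\Q_p)\times G(\A_f^p)$, for a unit $u$. The sections which vanish there have no ordinary part. Indeed, the four valuations \eqref{eq:slopes} are distinct for $w=1$, and the other Bruhat cells give other orderings of them. Hence $z_\fm-u\sC_mE(f_\chi)$ is cuspidal.

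For the same reason, the ordinary part of an irreducible representation of $G(\Q_p)$ has dimension at most one. So $\mathbb H$ acts semisimply on the cuspidal part of $H^1_\fm$. It follows that $\ft z_\fm=\lambda(\ft)u\sC_mE(f_\chi)$ in $\cH$.

\emph{Step 4: conclusion.} The functional $\ft'\mapsto\cP_r(\ft'z)$ is bounded on the ring $\mathbb H$, by Proposition \ref{prop:int}. So the finitely many systems of eigenvalues which occur in it are integral. Choose $x\in\mathbb H\otimes\cO_{\C_p}$ which is a unit at those congruent to $\lambda$ and a non-unit at the others. Then $\cP_r(x^{j!}\ft z)\to\cP_r(\ft z_\fm)$ as $j\to\infty$, so the limit is bounded. Proposition \ref{prop:unfold} finishes the proof.
\end{proof}

\subsection{Construction of Selmer classes}
We apply Ribet's method in the form given in \cite{bc09}. The determination of the sign follows \cite{be2}.

\begin{prop}\label{prop:ribet}
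There is an element $\ft$ as in Proposition \ref{prop:spec} with $\lambda(\ft)=D_m^\Sigma$ in $\cO[\cG]$.
\end{prop}
\begin{proof}
\emph{Step 1: Galois representations.} Let $\Pi$ be a cuspidal representation contributing to $H^1_\fm$. Its infinitesimal character $(k+\frac12,\frac12,-\frac12,-k-\frac12)$ is regular and integral, so $\Pi$ is cohomological (\cite{sa}). By \cite[Theorem 2.3.3]{acc}, there is a representation $r_\Pi$ of $G_K$ which is unramified outside $S$, de Rham at $p$, and compatible with $\Pi$ at all split places. Its reduction is $\bar r_1\oplus\bar r_2$.

The base change of $\Pi$ is built from conjugate self-dual cuspidal representations (\cite[Proposition 1.2]{hltt}). No twist of $\bar r_i$ is conjugate self-dual, so the base change is cuspidal. Thus $r_\Pi$ is pure of weight $1$. By \cite{bc11}, it has a symmetric pairing with $\langle gx,g^cy\rangle=\varepsilon(g)^{-1}\langle x,y\rangle$.

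By \eqref{eq:slopes}, the Newton and Hodge slopes at $\fp$ are both $(-k,0,1,k+1)$. So $r_\Pi$ is upper triangular at $\fp$. Its diagonal characters reduce, in order, to those of $r_1^+,r_2^+,r_1^-,r_2^-$. These four residual characters are distinct, by (Dist) and $p>k+2$.

The representation $r_\Pi$ is irreducible. Otherwise it would have a constituent lifting $\bar r_1$. The determinant of this constituent would have the Hodge--Tate weights of $\varepsilon^{k-1}$ at $\fp$ and at $\bar\fp$, which contradicts purity.

\emph{Step 2: the cocycle.} Let $\mathbb T$ be the image of $\mathbb H$ in the product of the coefficient rings of all these $\Pi$, for all $\chi$. Let $I=\lambda(\ker(\mathbb H\to\mathbb T))$ and $R'=\cO[\cG]/I$. Then $R'$ is a quotient of $\mathbb T$, and we must show that $D_m^\Sigma=0$ in $R'$. We may assume that $R'\ne0$.

Let $\mathcal A$ be the image of $\mathbb T[G_K]$ under $\prod r_\Pi$. It has the anti-involution $g^*=\varepsilon(g)^{-1}(g^c)^{-1}$. By \cite[Theorem 1.4.4, Proposition 1.5.1, Lemma 1.8.2]{bc09}, we can write
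\[
 \mathcal A=\begin{pmatrix}{\rm M}_2(\mathbb T)&{\rm M}_2(\mathcal B)\\{\rm M}_2(\mathcal C)&{\rm M}_2(\mathbb T)\end{pmatrix},\qquad g=\begin{pmatrix}A_g&B_g\\C_g&D_g\end{pmatrix},
\]
where $\mathcal B\mathcal C$ maps to zero in $R'$ and $*$ exchanges the two diagonal idempotents. As the pairing is symmetric, in dual bases we have $A_{g^*}={}^tD_g$ and $C_{g^*}={}^tC_g$.

The $\mathbb T$-module $\mathcal C$ is faithful because every $r_\Pi$ is irreducible. So $\mathcal C'=\mathcal C\otimes_{\mathbb T}R'$ has Fitting ideal zero over $R'$. The algebra $\mathcal A$ maps onto the lower triangular algebra $\mathcal A'$ with diagonal blocks ${\rm M}_2(R')$ and lower block ${\rm M}_2(\mathcal C')$. We obtain a cocycle $\zeta(g)=C_gA_g^{-1}$ of $G_K$ with values in $\bT\otimes\mathcal C'$. Since $G_K$ generates $\mathcal A'$, its class is non-zero in every non-zero quotient of $\mathcal C'$.

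Complex conjugation acts on $\bT=\As(r_2)(1)$ by $x\mapsto-{}^tx$. The identities above give
\[
 -{}^t\zeta(g^c)=-D_gC_{g^{-1}}=\zeta(g).
\]
So the class of $\zeta$ descends to $G_\Q$.

\emph{Step 3: the condition at $p$.} By Hensel's lemma, the image of $\mathbb T[G_{K_\fp}]$ contains orthogonal idempotents $i_1,\dots,i_4$ belonging to the four residual characters. They satisfy $i_agi_b=0$ for $a>b$ and $g\in G_{K_\fp}$. In $\mathcal A'$, the idempotent $i_1+i_3$ is conjugate to the first diagonal idempotent by a unipotent element. Using it changes $\zeta$ by a coboundary. For $g\in G_{K_\fp}$ we have
\[
 (i_2+i_4)\,g\,(i_1+i_3)=i_2\,g\,i_3\in F^+\bT\otimes\mathcal C' .
\]
Hence $\zeta\in\Sel_m^\Sigma(\mathcal C')$.

By Lemma \ref{lem:sel}, $\zeta$ defines a homomorphism to $\mathcal C'$ from an $R_m$-module with Fitting ideal $(D_m^\Sigma)$. It is surjective by Step 2. So $D_m^\Sigma$ lies in the Fitting ideal of $\mathcal C'$, which is zero in $R'$.
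\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Fix a point $\kappa:\Lambda\to\cO'$, where $\cO'$ is the ring of integers of a finite extension of $\Q_p$. Since $\sL_1\ne0$, it suffices to prove that ${\rm ord}_\kappa D_1={\rm ord}_\kappa\sL_1$ for every $\kappa$. Choose $\sigma$ as in Lemma \ref{lem:sigma}.

After scaling by a fixed power of $p$, we have $\sL_m\in\widehat R_m$. Propositions \ref{prop:spec} and \ref{prop:ribet} show that $D_m^\Sigma\sC_m\sN_m/\sL_m^\Sigma$ is bounded, and the Euler factors at $\Sigma$ cancel. So there is a constant $C$ such that $e_m=p^C\sC_m\sN_m$ lies in $\widehat R_m$ and
\begin{equation}\label{eq:key}
 D_me_m\equiv\sL_m\,u_{m,n}\pmod{\omega_n},\qquad u_{m,n}\in\widehat R_m,
\end{equation}
for all $m$ and $n$. We have $\kappa(e_1)\ne0$, and each Taylor coefficient of $\omega_n$ at $\kappa$ tends to $0$ as $n\to\infty$. The case $m=1$ therefore gives
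\[
 {\rm ord}_\kappa D_1\ge{\rm ord}_\kappa\sL_1 .
\]
Suppose that this inequality is strict; this includes the case $D_1=0$. Put $T_\kappa=\bT\otimes_\kappa\cO'$ and $M_\kappa=T_\kappa^\vee(1)$. Let $d\ge1$ be the rank of $\Sel_1(\cO')$. We derive a contradiction.

\emph{Step 1: choice of primes.} The character $F^+T_\kappa$ is not cyclotomic, because $\beta_\fp\beta_{\bar\fp}(p)$ has complex absolute value less than $p^{k+1}$. By global duality, the dual Selmer group of $M_\kappa$ then also has rank $d$. Let $\zeta_1,\dots,\zeta_d$ and $\zeta_1',\dots,\zeta_d'$ be independent classes in the two groups.

By (Cent), there is an element $g_0\in G_\Q\setminus G_K$ with $\varepsilon(g_0)=\omega(g_0)=1$. Its eigenvalues on $T_\kappa$ and on $M_\kappa$ are $1,-1,a,a^{-1}$, where $a^{\pm1}$ are those of $\rho(g_0^2)$. Using (Im) and the inertia group at $\ell_0$, we arrange that $\bar a\ne\pm1$ and $\eta(g_0)\ne1$. The $g_0$-coinvariants of $T_\kappa$ and $M_\kappa$ are then free of rank one.

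Let $K'$ be the extension of $K^{\rm ab}$ cut out by $\rho\times\rho^c$. The group ${\rm Gal}(K'/K)$ has a central element which acts by $-1$ on $T_\kappa$ and $M_\kappa$. So our classes remain independent on $G_{K'}$. By absolute irreducibility, the values of $(\zeta_j)_j$ on $G_{K'}$ span $T_\kappa^d[1/p]$, and similarly for $(\zeta'_j)_j$. Consider
\[
 \det(\zeta_j(g_ig_0))\quad\text{and}\quad\det(\zeta'_j(g_ig_0)),
\]
with entries in the coinvariants, as functions of $g_1,\dots,g_d\in G_{K'}$. They are non-zero polynomial functions on the $\Z_p$-module of values of the cocycles. We fix $g_1,\dots,g_d$ at which both are non-zero.

For each $N$, choose primes $\ell_1,\dots,\ell_d$ whose Frobenius elements approximate the $g_ig_0$ modulo $p^{N+d}$, and put $m=\prod\ell_i$. The two localization matrices at these primes have determinants whose valuations do not depend on $N$, for $N$ large. We have $\kappa(P_{\ell_i})\equiv0\bmod p^N$. The Euler factors at $\ell_i$ removed from $\sN_m$ and $\sC_m$ are residually $(1-a)^2(1-a^{-1})^2$ and $1-\eta(g_0)^{\pm2}$. These are units, so $e_m$ maps to a unit times $e_1$.

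\emph{Step 2: the analytic leading term.} Let $J$ be the augmentation ideal of $\cO_{\C_p}[\Delta_m]$. We claim that $\kappa(\sL_m)\in(J^d,p^N)$. Let ${\rm pr}_i$ be the endomorphism which sends $\Delta_{\ell_i}$ to $1$. Then $\prod_i(1-{\rm pr}_i)$ has image in $J^d$. Moreover ${\rm pr}_i\sL_m=P_{\ell_i}\sL_{m/\ell_i}$, and $\kappa(P_{\ell_i})\in(J,p^N)$. The claim follows by induction on the number of primes.

Map $\widehat R_m$ to $(\cO_{\C_p}/p^N)[x]/(x^{d+1})$ by $\kappa$, sending a generator of each $\Delta_{\ell_i}$ to $1+x$. By the claim, $\sL_m$ maps into $(x^d)$.

Project \eqref{eq:key} to $\widehat R_1$. Both $D_m$ and $\sL_m$ acquire the factor $\prod P_{\ell_i}$. As the inequality is strict, $\kappa(u_{m,n})$ has augmentation tending to $0$ as $n\to\infty$. So for large $n$, the element $u_{m,n}$ maps into $(x)$ and $\omega_n$ maps to $0$. Thus $D_me_m$ maps to $0$. The constant term of the image of $e_m$ has the valuation of $\kappa(e_1)$. Hence, with $C$ independent of $N$,
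\begin{equation}\label{eq:van}
 p^CD_m=0\quad\text{in }(\cO'/p^N)[x]/(x^{d+1}).
\end{equation}

\emph{Step 3: the algebraic leading term.} Let $\cO_j=\cO'/p^j$ with $j\le N$, and let $l_j$ be its length. We claim that
\begin{equation}\label{eq:upper}
 {\rm length}\,\Sel_m(\cO_j[x]/x^2)\le d\,l_j+C,
\end{equation}
with $C$ independent of $j$ and $N$.

Pair a class in $\Sel_m(\cO_j)$ with the $\zeta'_i$ and apply the reciprocity law. This shows that its singular parts at $\ell_1,\dots,\ell_d$ are killed by a fixed power of $p$. So the $\zeta_i$ generate a submodule of bounded index in $\Sel_m(\cO_j)$, which therefore has length at most $d\,l_j+C$.

A class which lifts to $\cO_j[x]/x^2$ has zero cup product with the character $\Delta_m\to\cO_j$ defined by $x$. This character is totally ramified at each $\ell_i$. Cup product with it is an isomorphism from $H^1_{\rm ur}(\Q_{\ell_i},T_\kappa/p^j)$ onto $H^2(\Q_{\ell_i},T_\kappa/p^j)$. So a combination of the $\zeta_i$ which lifts has zero localization at every $\ell_i$. Such combinations form a module of bounded length. This proves \eqref{eq:upper}.

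Finally, take the minimal matrices of Lemma \ref{lem:sel}, with entries in $(\cO'/p^N)[x]/(x^{d+1})$. Their size is the dimension of the residual Selmer group, which is bounded as $N$ varies. By compactness, a subsequence converges to a matrix over $\cO'[x]/(x^{d+1})$. Its determinant is zero by \eqref{eq:van}, and its corank at $x=0$ is at least $d$.

Invert $p$ and consider the elementary divisors $x^{a_i}$ of the limit. At least $d$ of the $a_i$ are positive, and $\sum a_i\ge d+1$. Hence its kernel modulo $x^2$ has rank $\sum\min(a_i,2)\ge d+1$. For each $j$ and suitable large $N$, the left side of \eqref{eq:upper} is therefore at least $(d+1)l_j$. This is a contradiction for large $j$, and Theorem \ref{thm:main} is proved.\qed

\begin{proof}[Proof of Corollary \ref{cor:bk}]
By Lemma \ref{lem:sel}, the Selmer group at $\kappa$ is finite if and only if $\kappa(D_1)\ne0$. At a finite-order character, \eqref{eq:Lp} is non-zero by absolute convergence. At such a character $H^1_f(\Q_p,(T_\kappa/F^+)[1/p])=0$, by (Dist) and the signs of the Hodge--Tate weights. So the Bloch--Kato Selmer group is contained in Greenberg's.
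\end{proof}

\section{Local integral at unramified and tame places}\label{sec:tame}

In this section, we compute \eqref{eq:J} at the primes $\ell\ne p$. The unramified formula belongs to the theory of \cite{grs}; we include the computation in our case.

\begin{prop}\label{prop:ur}
For $\ell\notin S$ we have
\[
 J_\ell=\frac{L_\ell(s+\frac12,\pi\otimes\tilde\chi\sigma)\,L_\ell(s+\frac12,\pi\otimes\tilde\chi\sigma^{-c})}{L_\ell(2s+1,\As(\pi)\otimes\chi)} .
\]
\end{prop}
\begin{proof}
The Iwasawa decomposition reduces the outer integral to $a\in A_H=K_\ell^\times$. Move $a$ to the left of $\bw$. Then $\phi_\ell$ confines the $U$-coordinate to $-a+\cO_{K,\ell}$. If $a$ is integral, the integral over the centre of $N_Q$ gives $W_f({\bf m}(\diag(1,a)))-W_f({\bf m}(\diag(\ell,a)))$.

Let $S_{i,j}$ be the character of $\GL_2$ with highest weight $(i,j)$, and put $S_{0,1}=0$. Let $\theta_v$ be the Satake matrix of $(\pi\otimes\tilde\chi)_v|\cdot|^{s+1/2}$.

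If $\ell$ is inert and $y=\sigma(\ell)$, the Casselman--Shalika formula gives
\[
 J_\ell=\sum_{i\ge0}\frac{y^{i+1}+y^{-i}}{1+y}\bigl(S_{i,0}(\theta)-S_{i,1}(\theta)\bigr)=\frac{\det(1-\theta)\,(1-\det\theta)}{\det(1-y\theta)\det(1-y^{-1}\theta)} .
\]
If $\ell=v\bar v$ splits, put $y=\diag(\sigma(v),\sigma(\bar v)^{-1})$. There are then further terms, in which one component of $a$ is not integral. We get
\begin{align*}
 J_\ell={}&\sum_{i,j\ge0}S_{i,-j}(y)\bigl(S_{i,0}(\theta_v)S_{j,0}(\theta_{\bar v})-S_{i,1}(\theta_v)S_{j,1}(\theta_{\bar v})\bigr)\\
 &+\sum_{i\ge j\ge1}\bigl(S_{i,j}(y)S_{i,j}(\theta_v)+S_{i,j}(y^{-1})S_{i,j}(\theta_{\bar v})\bigr)\\
 ={}&\frac{\det(1-\theta_v\otimes\theta_{\bar v})}{\det(1-\theta_v\otimes y)\det(1-\theta_{\bar v}\otimes y^{-1})} .
\end{align*}
In both cases the last equality follows from Weyl's character formula by summing geometric series.
\end{proof}

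\begin{prop}\label{prop:tame}
For $\ell\mid m$, the integral $J_\ell(f_\chi)$ is a power of $\ell$. For $\ell\in\Sigma$, it is a non-zero constant. In both cases it is independent of $\chi$ and $s$.
\end{prop}
\begin{proof}
The group $\bw^{-1}\bar N_P\bw$ lies in $HN_Q$ and gives a chart of $B_HL_0\backslash HN_Q$. In this chart, $f_\chi$ is supported on a small subgroup which fixes $\phi_\ell$ and $W_{h,\ell}$. So $J_\ell$ is the volume of this subgroup times an integral over $a\in K_\ell^\times$. The function $\phi_\ell$ confines $a$ to a subgroup on which the integrand has the constant value $W_{h,\ell}(1)W_f(\bw)$. For $\ell\mid m$, this value is $1$ and all the groups involved are pro-$\ell$.
\end{proof}

\section{Local integral at the $p$-adic place}\label{sec:p}

In this section, we reduce the integral of $f^{\rm ord}$ to that of $f^{\rm big}$ by functional equations, in the spirit of \cite{llss}. Let $\varsigma$ be the representation of $\GL_2(\Q_p)$ induced from $(\sigma_\fp,\sigma_{\bar\fp}^{-1})$.

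\begin{prop}\label{prop:p}
At $s=k/2$ we have
\[
 p^{5r}\flat_1(t_0)^{-r}J_p(t_0^rf^{\rm ord})\doteq\frac{\gamma_p(\chi)}{\prod_{\lambda\in\{\sigma,\sigma^{-c}\}}\prod_{v\mid p}\gamma(\frac{k+1}2,\alpha_v\tilde\chi_v\lambda_v)} .
\]
\end{prop}
\begin{proof}
For any principal series ${\rm Ind}_B(\mu_1,\dots,\mu_4)$, define $J_p$ by \eqref{eq:J}, using Jacquet's integral on the Levi of $P$. It is a rational function of the parameters. Let $M_i$ be the $i$-th simple intertwining operator, and put $M_i^*=\gamma(0,\mu_i/\mu_{i+1})M_i$. We claim that
\[
 J^\natural=\gamma(\tfrac12,\varsigma\otimes\mu_1)\,\gamma(\tfrac12,\varsigma\otimes\mu_2)\,J_p
\]
satisfies $J^\natural\circ M_i^*=\pm J^\natural$. Here and below the signs are values of characters at $-1$, and they do not depend on $\chi$.

For $i=1,3$, the claim is the functional equation of Jacquet's integral. For $i=2$, give $\mu_1$ and $\mu_4^{-1}$ large exponents. Then
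\[
 J_p(f)=\int_{N_Q}\int_{N^+\backslash H}f(g\bw u)\,W_{h,p}(g)\,(\omega_\psi(g)\omega_\psi(u)\phi)(1)\,dg\,du .
\]
After integration over the centre of $H$, the inner integral is the $\GL_2\times\GL_2$ integral of \cite[Section 14]{ja}. Its Eisenstein section is $f(\,\cdot\,\bw u)\in{\rm Ind}(\mu_2,\mu_3)$. Its second Whittaker function comes from $\omega_\psi$, and lies in the principal series determined by $\mu_\fp^{-1}$ and the condition on central characters.

By the functional equation in \cite{ja}, applying $M_2^*$ multiplies this integral by
\[
 \pm\gamma(\tfrac12,\varsigma\otimes\mu_2)\,\gamma(\tfrac12,\varsigma^\vee\otimes\mu_3^{-1})=\pm\frac{\gamma(\frac12,\varsigma\otimes\mu_2)}{\gamma(\frac12,\varsigma\otimes\mu_3)} .
\]
This proves the claim.

The operator which sends $f^{\rm big}$ to $f^{\rm ord}$ inverts the pairs $(b_2,a_2)$, $(b_2,a_1)$ and $(b_1,a_1)$. Hence
\[
 J_p(t_0^rf^{\rm ord})=\pm\frac{\gamma(1,a_2/b_2)\,\gamma(1,a_1/b_2)\,\gamma(1,a_1/b_1)}{\gamma(\frac12,\varsigma\otimes a_1)\,\gamma(\frac12,\varsigma^\vee\otimes b_2^{-1})}\,J_p(t_0^rf^{\rm big}).
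\]
This fraction is the right side of the statement.

The section $t_0^rf^{\rm big}$ is supported on $B\bw\,t_0^rN_0't_0^{-r}$. The group $t_0^rN_0't_0^{-r}$ has volume $p^{-10r}$, and it fixes $\phi_p$ and $W_{h,p}$. What remains is an integral over $A_0$, in which $\phi_p$ cancels the character of the section. So $J_p(t_0^rf^{\rm big})$ is a fixed non-zero constant times $p^{-10r}f^{\rm big}(\bw t_0)^r$. Finally, $p^{-5}\flat_1(t_0)^{-1}f^{\rm big}(\bw t_0)$ is the $U_{t_0}$-eigenvalue, which is a unit of $\cO[\cG]$.
\end{proof}

\section{Local integral at the infinite place}\label{sec:inf}

In this section, we evaluate the archimedean integral. Its integrand is an exact form, so the integral reduces to a boundary value.

\begin{prop}\label{prop:inf}
The integral $J_\infty$ converges for ${\rm Re}(s)\ge k/2$. Its value at $s=k/2$ is non-zero and independent of $\chi$.
\end{prop}
\begin{proof}
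On the cone we use the coordinates $u=Y_{12}/Y_{11}$ and $\varrho=\sqrt{\det Y}/Y_{11}$. By the formulas in \cite{hi94}, the Whittaker term of the Eichler--Shimura--Harder form is $d\Psi$. The value of $\Psi$ at $((1,x),(1,x'))$ is
\[
 e(u+\bar u)\sum_{0\le i,j\le k}\Psi_{ij}(\varrho)\,(x-u)^i(x'-\bar u)^j,\qquad
 \Psi_{ij}(\varrho)=c_{ij}\int_\varrho^\infty t^{2k+2-i-j}K_{i-j}(4\pi t)\frac{dt}t,
\]
with $c_{00}\ne0$. Each $\Psi_{ij}$ is continuous at $0$ and rapidly decreasing. The value $\Psi_{00}(0)$ is a non-zero multiple of $\Gamma(k+1)^2$.

Write $Z=X+iY$ and $\tau'=x_1+iy_1$. The coordinates $\tilde u,\tilde\varrho$ of ${\rm Im}(\bw Z)$ satisfy
\[
 \tilde u=-X_{12}+\frac{Y_{12}x_1}{y_1},\qquad\tilde\varrho=\frac{|\tau'|\sqrt{\det Y}}{y_1},\qquad
 Z_{12}+\tilde u=\frac{Y_{12}\tau'}{y_1},\qquad Z_{21}+\bar{\tilde u}=\frac{Y_{21}\tau'}{y_1}.
\]
The $\flat$-component of the translate of $\Psi$ by $\bw$ is $\tau'^{-2k-2}$ times its value at $(x,x')=(-Z_{12},-Z_{21})$. So its Fourier coefficient of index one in $x_1$ is $b(Y)q^\xi$, where $\xi=\left(\begin{smallmatrix}1&-1\\-1&0\end{smallmatrix}\right)$ and
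\[
 b(Y)=e^{2\pi{\rm tr}\,\xi Y}\int_\R\frac{e\bigl((2{\rm Re}(Y_{12})/y_1-1)x_1\bigr)}{\tau'^{2k+2}}\sum_{i,j}\Psi_{ij}(\tilde\varrho)\Bigl(\frac{-\tau'}{y_1}\Bigr)^{i+j}Y_{12}^iY_{21}^j\,dx_1 .
\]
The matrix $\xi$ is a $U$-translate of $\diag(1,-1)$, and $W_{h,\infty}$ corresponds to $e(\tau)$. By \eqref{eq:theta} and the identity $\Theta\db=\db\Theta$, the integral $J_\infty$ at $s=k/2$ is a non-zero constant times
\[
 \int_0^\infty\frac{d}{dy}\Bigl(\int_\C b(Y)\,e^{-4\pi|v|^2}dv\Bigr)dy,\qquad Y_{22}=\det Y=y,\quad Y_{12}=y+\sqrt y\,v .
\]

On this domain ${\rm tr}\,\xi Y=1+|v|^2-y$. The $(i,j)$-term of the sum has absolute value $\tilde\varrho^{\,i+j}|\Psi_{ij}(\tilde\varrho)|\,|\sqrt y+v|^{i+j}$. So the inner integral tends to $0$ as $y\to\infty$. As $y\to0$ we have $\tilde\varrho\to0$ and $Y_{12}\to0$. By dominated convergence only the term $i=j=0$ survives, and $b(Y)$ tends to
\[
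 \Psi_{00}(0)\int_\R\tau'^{-2k-2}e(-\tau')\,dx_1=\Psi_{00}(0)\,\frac{(-2\pi i)^{2k+2}}{(2k+1)!}\ne0 .
\]
This gives the non-vanishing.

For the convergence, note that $d\Psi$ has invariant norm $O(\min(1,\varrho))$. With respect to $dx_1\,dv\,dy/y$, the integrand of $J_\infty$ is thus bounded by $|\tau'|^{-2k-1}\sqrt y\,e^{-2\pi(y+|v|^2)}$ times a polynomial in $y$ and $|v|$. Changing $s$ multiplies it by $(y/|\tau'|^2)^{s-k/2}$, which preserves integrability for ${\rm Re}(s)\ge k/2$.
\end{proof}

\end{document}
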